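\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}\newcommand{\D}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}
\newcommand{\M}{\mathsf M}\newcommand{\V}{\mathsf V}\newcommand{\bU}{\mathbf U}
\newcommand{\y}{\langle y\rangle}

\title[Non-uniqueness for the degenerate Cahn-Hilliard equation]{Non-uniqueness for the Cahn-Hilliard equation with degenerate mobility and logarithmic potential}
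\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Cauchy problem for the binary Cahn-Hilliard equation with mobility $u(1-u)$ and logarithmic potential has no uniqueness, at any temperature and without external forces. A single $H^2$ datum, which touches a pure phase at one point, generates a continuum of solutions. They are smooth and strictly separated for positive times and satisfy the energy equality. It follows that the local limit of nonlocal cross-diffusion Cahn-Hilliard systems is non-unique for every number of species, all coefficients and every dimension. The proof constructs a thin neck which opens and closes periodically in logarithmic time and amplifies the mass passing through it.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns uniqueness for the cross-diffusion Cahn-Hilliard system
\begin{equation}\label{sys}
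\partial_tu_i=\operatorname{div}\sum_{j\ne i}L_{ij}u_iu_j\nabla(\mu_i-\mu_j),\qquad
\mu_i=\ln u_i-\sum_ja_{ij}u_j-\sum_jc_{ij}\Delta u_j
\end{equation}
on the flat torus $\T^d$. The unknowns $u_0,\dots,u_n\ge0$ are volume fractions with sum one. The coefficients $L_{ij}>0$, $a_{ij}$ and $c_{ij}$ are symmetric, and $(c_{ij})$ is positive definite. Davoli, Marino, Pietschmann and Zamponi \cite{DMPZ} obtain weak solutions of \eqref{sys} with $H^2$ data as limits of nonlocal models, along subsequences. It is natural to ask whether the limit problem determines the evolution.

The question is already present for two species. Then \eqref{sys} is the classical equation
\begin{equation}\label{CH}
\partial_tu=L_{01}\operatorname{div}\Big(u(1-u)\nabla\Big(\ln\frac u{1-u}-\bar au-\bar c\,\Delta u\Big)\Big),\qquad\bar c>0 .
\end{equation}
We answer it in the negative for \eqref{CH}, and hence for all systems \eqref{sys}. We first recall what is known.

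\subsubsection*{Degenerate Cahn-Hilliard equations}
Weak solutions were constructed by Yin \cite{Yin} in one dimension and by Elliott and Garcke \cite{EG96} in general. Their uniqueness has been open since then; see the recent account in \cite{CGR}. For positive mobilities, uniqueness holds in two dimensions \cite{CGGG}.

\subsubsection*{Multicomponent and nonlocal models}
Existence results with degenerate mobility matrices are in \cite{EG97,EMP,DMPZ}. Weak-strong uniqueness for the related Maxwell-Stefan-Cahn-Hilliard system is proved in \cite{HJT}. For nonlocal-to-local limits we refer to \cite{DRST,DMPZ}.

\subsubsection*{The thin-film equation}
Near a pure phase the leading part of \eqref{CH} is $u_t+(uu_{xxx})_x=0$. The examples of non-uniqueness for thin-film equations in \cite{BBD,CKV} compare a solution which keeps a zero with one which loses it. Uniqueness is known near special profiles \cite{GKO,John}, and under conditions on the contact points which exclude thin necks \cite{TC}. Necks carrying a flux are familiar from the study of pinch-off \cite{CDG,ABB}. In \eqref{CH} the logarithm adds a linear diffusion, which tends to lift zeros. All our solutions lose their zero at once.

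\subsubsection*{Non-uniqueness through instability}
The idea of deriving non-uniqueness from an instability in similarity variables is taken from \cite{JS,ABC}. Transfer of information from small to large scales is the mechanism of \cite{CP}. We also use approximate solutions of high order, as in \cite{Gre}, and we prescribe traces at a point and solve sideways, as in \cite{LMR}.

\subsection*{Contribution and structure of the paper}
Our result has three main features.
\begin{itemize}
\item[(a)] It holds for the unforced binary equation, with the physical mobility and potential, already in one dimension.
\item[(b)] The solutions are classical and strictly separated for $t>0$. No energy, entropy or contact angle condition distinguishes them.
\item[(c)] The instability is proved by hand, through an explicit feedback loop.
\end{itemize}

The loop can be described informally as follows. Near its minimum the solution is close to a parabola with a small positive height, the neck. A jump of curvature across the neck drives a flux whose size depends on that height, so a very narrow neck acts as a sensitive valve. While the neck is narrow, a small change of its height moves mass from one side to the other. While it is wide and asymmetric, the displaced mass produces a change of height, which the next narrow phase amplifies. The wide phases also make the curvature grow towards small scales, and this renders the diffusion negligible.

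Section \ref{s2} states the results. In Section \ref{s3} we construct an approximate solution with these phases. Section \ref{s4} analyses the linearized problem, and Section \ref{s5} concludes the proof.

\section{Setting of the problem and main results}\label{s2}

\subsection{Formulation of the model}
Let $\T=[-\frac12,\frac12]$ with its endpoints identified. We consider
\begin{equation}\label{eq}
u_t+\F(u)_x=0\quad\text{on }\T,\qquad\F(u)=m(u)u_{xxx}-D(u)u_x,
\end{equation}
where
\begin{equation}\label{hyp}
m,D\in C^\infty([0,1]),\qquad m(0)=0,\quad m'(0)=1,\quad m>0\text{ in }(0,1).
\end{equation}
After rescaling time, \eqref{CH} has this form, with $m=u(1-u)$ and $D=(1-\bar am)/\bar c$.

\subsection{Notion of solution and statement of main results}

\begin{definition}\label{def}
A regular solution of \eqref{eq} with datum $u^0$ is a function
$u\in C([0,T];H^1(\T))\cap L^2(0,T;H^2(\T))$ with $u(0)=u^0$ such that
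\begin{enumerate}
\item $u$ is smooth on $\T\times(0,T]$, takes values in $(0,1)$ there, and solves \eqref{eq};
\item $\int_0^T\int_\T\big(m(u)u_{xxx}^2+u_x^2/m(u)\big)<\infty$.
\end{enumerate}
\end{definition}

Regular solutions of \eqref{CH} are weak solutions in the sense of \cite{EG96,DMPZ}. The energy and entropy identities hold on $[t_1,t_2]$ for $t_1>0$ by smoothness, and for $t_1=0$ by continuity in $H^1$.

\begin{theorem}\label{main}
Assume \eqref{hyp} and let $2\le p<\infty$. There are $T>0$ and $u^0\in W^{2,p}(\T)$ such that \eqref{eq} has a continuum of distinct regular solutions on $[0,T]$ with datum $u^0$.

The datum is smooth with values in $(0,1)$ on $\T\setminus\{0\}$. Near $0$ it is comparable to $|x|^\beta$ for some $\beta<2$. Outside a neighbourhood of $0$ it may be any smooth function with values in $(0,1)$.
\end{theorem}

\begin{corollary}\label{cor}
For all $n\ge1$, $d\ge1$ and all coefficients $L_{ij},a_{ij},c_{ij}$, there is a datum in $H^2(\T^d)^{n+1}$ for which \eqref{sys} has a continuum of weak solutions satisfying the energy equality.
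\end{corollary}

\begin{remark}\label{rem}\rm
The proof gives, for each of the solutions, times $t_k\to0$ with $u(t_k)\to u^0$ in $H^2$. Each solution is therefore a limit of classical solutions with smooth, strictly separated data. Consider any approximation of \eqref{CH}, nonlocal or numerical, which converges to the classical solution for such data. By a diagonal argument it reaches every one of our solutions along suitable data converging to $u^0$ in $H^2$. We do not determine what a given approximation selects when the datum is kept fixed. Nor do we claim that a smooth, strictly separated datum can lose uniqueness at a later time.
\end{remark}

\subsection{Notation}
We choose a large integer $N\ge10$, then a small $b>0$, and then a small final time. Put
\[
\ell=\ln\tfrac1b,\qquad P=\ell/100,\qquad\Lambda=e^P=b^{-1/100},\qquad y_0=b^{1/10},\qquad R=b^{-N}.
\]
We write $f\lesssim g$ if $|f|\le Cg$, and $f\preceq g$ if $|f|\le C\ell^kg$. Here $C$ and $k$ may depend on $N$ but not on $b$. Constants which depend on $b$ are denoted by $C_b$.

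Set $\y=(1+y^2)^{1/2}$ and
\[
\sigma(\tau)=b^{3/4}\exp\big(-40\,\ell\sin^2(\pi\tau/P)\big),\qquad q=y^2+\sigma^2 .
\]
Then $b^{41}\le\sigma\le b^{3/4}$, and all derivatives of $\ln\sigma$ are bounded. We write $f=\cO(g)$ if every derivative $\partial_\tau^i(\sqrt q\,\partial_y)^jf$ is bounded by $C(\ell+\ln\y)^kg$, with $C,k$ depending also on $i,j$. For functions of $y>0$ alone we use $y\partial_y$ instead. Finally, $\chi$ is an even cut-off which equals one on $[-1,1]$ and is supported in $(-2,2)$, and $\chi_a(y)=\chi(y/a)$.

\section{Construction of an approximate solution}\label{s3}

\subsection{Similarity variables}
Given small $P$-periodic functions $\rho(\tau)$ and $c(\tau)$, set
\[
s=e^\tau,\quad A=\exp\int_0^\tau\rho,\quad t=\int_{-\infty}^\tau\frac sA\,d\tau',\quad X=\int_{-\infty}^\tau c\sqrt s\,d\tau',\quad y=\frac{x-X}{\sqrt s}.
\]
Note that $t$ is comparable to $s/A$. For functions $U(y,\tau)$ and $J(\tau)$ let $v=U_y$ and
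\begin{equation}\label{bU}
\bU(x,t)=As^{3/2}U(y,\tau)-\int_{-\infty}^\tau As^{3/2}J\,d\tau'.
\end{equation}
Then $\bU_t+\bU_x\bU_{xxxx}=A^2\sqrt s\,F$, where
\begin{equation}\label{F}
F=(\D+\rho)U+vV-J,\qquad V=v_{yyy}-c,\qquad\D=\partial_\tau+\tfrac32-\tfrac y2\partial_y .
\end{equation}
So $\bU_x$ solves the thin-film equation if $F=0$. The linearization of $F$ in $U$ at $y^3/3$ is $\cH=\D+y^2\partial_y^4$.

\subsection{Two ordinary differential equations}
Let $\cH_\xi=y^2\partial_y^4-\frac y2\partial_y+\frac32+i\xi$, with $\xi$ in a fixed compact subset of $\R$. For $p\in\{2,3\}$ let $W_p$ be the power series solution of $\cH_\xi W_p=y^p$ which vanishes to order $p+2$.

\begin{lemma}\label{ode}
\begin{enumerate}
\item Let $f=\cO(y\y^2)$ vanish on $(0,a]$, where $b\le a\le1$. There are $\mu\preceq1$ and a solution of $\cH_\xi W=f+\mu y^p$ with $W=\mu W_p$ on $(0,a]$ and $W=\cO(y^3)$ on $[a,\infty)$.
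\item A polynomially bounded solution of $\cH_\xi W=\mu y^p$ is $\cO(y^3)$ on $[1,\infty)$, provided $\mu$ and its Cauchy data at $y=1$ are $\preceq1$.
\item Let $\cH_0W=f+\mu y^3$, where $W$ is polynomially bounded and $W^{(j)}(0^+)=0$ for $j\le2$. If $\int_0^1|f|\,dy/y\preceq1$ and $f=\cO(y^3)$ on $[1,\infty)$, then $\mu\preceq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the standard theory of irregular singular points \cite{Was}, the homogeneous equation has four solutions with differentiable expansions at infinity. One behaves like $y^{3+2i\xi}$. The others behave like powers of $y$ times $\exp(\frac32 2^{-1/3}\varpi y^{2/3})$, with $\varpi^3=1$. Exactly one of them grows exponentially.

Let the right-hand side be $\cO(y^3)$ on $[1,\infty)$. Solving the first order part of the equation gives a function which is $\cO(y^3)$ and leaves a remainder $\cO(y)$. Repeating this makes the remainder decay to any prescribed order, and variation of constants then removes it. Hence every solution is $\cO(y^3)$ plus a multiple $g(W)$ of the growing solution. The linear functional $g$ is controlled by the right-hand side and the Cauchy data at $y=1$. This proves (2).

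The coefficient of $y^{p+2+2k}$ in $W_p$ is a nonzero constant times
\[
\frac{\Gamma(k+\frac{p-1}2-i\xi)}{(2k+p+2)!\,(2k+p)!}.
\]
Such a hypergeometric series grows exponentially on the positive axis \cite[\S16.11]{DLMF}. Thus $g(W_p)\ne0$, uniformly in $\xi$ by continuity.

For (1), solve $\cH_\xi W^f=f$ with $W^f=0$ on $(0,a]$. Four integrations and Gronwall's lemma give $W^f=\cO(y^3)$ on $[a,1]$. Take $W=W^f+\mu W_p$ with $\mu=-g(W^f)/g(W_p)$.

For (3), note that $\cH_0y^3=0$. Subtract a multiple of $y^3$ from $\tilde W=W-\mu W_3$ so that $\tilde W'''(y_*)=0$, with $y_*$ small and fixed. Then
\[
\sup_{(0,y_*)}|\tilde W''|\le\int_0^{y_*}y|\tilde W''''|\le\int_0^1\frac{|f|}y+Cy_*^2\sup_{(0,y_*)}|\tilde W''| .
\]
Hence $g(\tilde W)\preceq1$, and $g(W)=0$ gives the claim.
\end{proof}

\begin{lemma}\label{ker}
There are an even function $\Phi$ and an odd function $\Psi$ in $C^2(\R)$, rapidly decaying with their derivatives, such that
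\[
\Phi=1-\tfrac14y^2+O(|y|^3),\qquad\Psi=y+O(y^2),\qquad c_*:=\int_\R\frac{\Psi(y)}y\,dy>0 .
\]
The function $\Phi_\lambda(x)=\Phi(x/\sqrt\lambda)$ satisfies
\begin{equation}\label{weak}
\int\partial_x^2\Phi_\lambda\,\phi_{xx}=-\int\partial_\lambda\Phi_\lambda\,\frac{\phi-\phi(0)}{x^2}\qquad\text{for }\phi\in H^2,
\end{equation}
and so does $\Psi_\lambda(x)=\Psi(x/\sqrt\lambda)$.
\end{lemma}

\begin{proof}
The equation $2yg'''=g$ on $(0,\infty)$ has a two-dimensional space of rapidly decaying solutions, and $g,g'$ have limits at $0$. If $g(0)=0$, multiplying $g'''=g/(2y)$ by $g'$ gives
\[
-g'(0)g''(0)=\int g''^2+\frac14\int\frac{g^2}{y^2}.
\]
So there are decaying solutions $g_0,g_1$ with $(g(0),g'(0))$ equal to $(1,0)$ and $(0,1)$. Moreover $\int_0^\infty g=2\int_0^\infty yg'''=2g'(0)$.

Set $\Phi=\frac12\int_{|y|}^\infty g_1$ and $\Psi=\int_0^yg_0(|\cdot|)$. Both $\Phi_\lambda$ and $\Psi_\lambda$ solve $(\partial_\lambda+x^2\partial_x^4)W=0$ for $x\ne0$, which gives \eqref{weak}. By \eqref{weak}, $\int\Psi_\lambda\Psi_{1-\lambda}x^{-2}dx$ is independent of $\lambda\in(0,1)$. It is positive at $\lambda=\frac12$ and tends to $c_*$ as $\lambda\to1$.
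\end{proof}

\subsection{The neck}
Let $d(\tau)=\operatorname{dist}(\tau,P\Z)$. The \emph{wide phases} are the intervals where $d\le P/10$. The \emph{windows} are
\[
I_k=\{|\tau-\tau_k|\le P/10\},\qquad\tau_k=-(k+\tfrac12)P,\qquad I=\bigcup_kI_k .
\]
Within distance $3$ of a window we have $\sigma\le b^{36}$.

We first define the asymmetry carried by the wide phases. In terms of the Bessel function $J_2$, let
\[
j(\zeta)=\zeta J_2(2\sqrt\zeta)-\frac{\zeta^2}2=\sum_{n\ge3}\frac{(-\zeta)^n}{n!\,(n-2)!},\qquad z(y,\tau)=s^{-3/2}e^{-s}j(\sqrt s\,|y|).
\]
Since $\zeta^2j''''=j+\zeta^2/2$, we have $\cH z=\frac12\sqrt s\,e^{-s}y^2$ for $y\ne0$. Put
\[
z^*=\partial_\tau\prod_{k=1}^{n_0}\Big(1-\frac2k\partial_\tau\Big)z .
\]
This operator removes the terms $s^{k/2}$, $k\le n_0$, from the expansion of $z$ at $s=0$. So $z^*$ and its derivatives in $\partial_\tau$ and $y\partial_y$ are bounded by $Ce^{-n_0|\tau|/2}|y|^3\y^C$. Moreover $\int_\R z^*d\tau=|y|^3/6$. Define
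\[
\gamma(\tau)=\sum_{k\in\Z}e^{-(\tau-kP)^2/(\epsilon_0\ell)},\qquad Z=b\,\gamma*z^*,
\]
with convolution in $\tau$. Then $Z$ is even in $y$, and
\begin{equation}\label{Z}
\cH Z=c_Z(\tau)y^2,\qquad Z=\frac\pi{12}r_Z(\tau)|y|^3+O(by^4)\quad\text{near }y=0 .
\end{equation}
Its integral over a period is
\begin{equation}\label{mean}
\int_0^PZ\,d\tau=\frac\pi{12}\,\mathsf r\,|y|^3,\qquad\mathsf r:=\int_0^Pr_Z=2b\sqrt{\epsilon_0\ell/\pi},\qquad\int_0^Pc_Z=0 .
\end{equation}
We fix the absolute constants $n_0$ large and $\epsilon_0$ small, so that, together with their derivatives,
\begin{equation}\label{env}
\gamma,\quad\frac{r_Z}b,\quad\frac{c_Z}b,\quad\frac Z{b|y|^3\y^C}\ \preceq\ \exp\big(-10^3\ell\,d^2/P^2\big).
\end{equation}
The right-hand side is at most $b^{-3/4}\sigma$, and at most $b^{10}$ outside the wide phases.

Next we open the valve in the windows. Let $\theta(\tau)=\Theta\,\gamma(\tau-P/2)$, where the constant $\Theta$ is determined by
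\begin{equation}\label{Theta}
-\frac{\pi\mathsf r}{4c_*}\int_{I_k}\theta\,d\tau=2\Lambda^{3/2}.
\end{equation}
Thus $\Theta\preceq\Lambda^{3/2}/b$. The flux through the neck will be
\[
J=\sigma r,\qquad r=r_Z+\sigma\theta .
\]
From \eqref{env} we obtain $r=\cO(b)$, $r-r_Z=\cO(b^8)$ and
\begin{equation}\label{r}
r\preceq b^{5/8}\sqrt\sigma,\qquad\frac r\sigma-1_I\theta\preceq b^{1/4},\qquad r\preceq b^8\ \text{outside the wide phases}.
\end{equation}

\begin{proposition}\label{prof}
For small $b$ there are smooth functions $\rho,c,U$, $P$-periodic in $\tau$, with the following properties.
\begin{enumerate}
\item $F=\cO(b^{4N}\sqrt q\,\y^2)$, $\ \rho,c=\cO(b)$, and $U-\sigma^2y-y^3/3=\cO(bq^{3/2})$.
\item For $|y|\ge y_0$,
\[
\frac vq-1-\frac{Z_y}{y^2}\preceq by_0\y^C,\qquad V-(Z_{yyyy}-c_Z)\preceq\frac{by_0\y^C}{|y|}.
\]
\item For $|y|\le1$,
\[
V-\frac{\sigma r}v\preceq\frac{\sigma^2}{\sqrt q}+b|y|,\qquad\frac vq-1\preceq|r|+\sigma^2+b|y| .
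\]
\item The mean value $\bar\rho$ of $\rho$ is negative.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi_\Xi$ be the projection onto the $\tau$-frequencies of modulus at most $\Xi$. There are at most $C\ell$ of them. Call a periodic function \emph{tame} if it is $\cO(b^{-C})$ and, for every $n$, there is $\Xi$ independent of $b$ with $f-\Pi_\Xi f=\cO(b^n)$. For functions of $(y,\tau)$ we allow a factor $\y^3$ in these bounds.

Tame functions of $\tau$ form an algebra which is stable under $\partial_\tau$. It contains $\sigma^{\pm1}$, $\ln\sigma$ and $\gamma$, because these are holomorphic and bounded by $b^{-C}$ on $|\operatorname{Im}\tau|\le\ell$. Hence it contains $r$.

Let $\mathcal A$ be the class of smooth functions on $\R$ with complete, differentiable expansions in terms $\zeta^i\ln^k|\zeta|$, $i\in\Z$, at $\pm\infty$. It is closed under products, differentiation and integration. A function has \emph{inner form} if it is a finite sum of terms $f(\tau)g(y/\sigma)$, with $f$ tame and $g\in\mathcal A$. Where $|y|$ is comparable to $y_0$ we have $\sigma/|y|\le b^{1/2}$. Expanding $g$ shows that a function of inner form is tame there.

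\emph{Step 1: first approximation.} Choose $\Xi$ so that $\hat Z=\Pi_\Xi Z$ differs from $Z$ by $\cO(b^2|y|^3\y^C)$. Lemma \ref{ode}(2), applied to each mode, gives $\hat Z=\cO(b|y|^3)$ away from $y=0$. Let $K_{yyyy}=\sigma r/q$, with zero Cauchy data at $y=0$. Since $K_{yyy}=r\arctan(y/\sigma)$, \eqref{Z} gives $K-\hat Z=\cO(by_0|y|^3)$ where $|y|$ is comparable to $y_0$. With $a=y_0/2$ put
\[
U=\sigma^2y+\frac{y^3}3+\chi_aK+(1-\chi_a)\hat Z,\qquad\rho=0,\qquad c=\Pi_\Xi c_Z .
\]
For $|y|\le a$ the term $qK_{yyyy}$ cancels $J$. For $|y|\ge2a$ we use $\cH\hat Z=cy^2$. Recalling that $\sigma^2\le b^{3/2}$, we obtain the following statement with $\delta=by_0$:
\begin{quote}
$(*)$ $F=\cO(\delta\sqrt q\,\y^2)$; the functions $\rho,c$ are tame; $U$ has inner form for $|y|\le a$ and is tame for $|y|\ge a$.
\end{quote}
We show that $(*)$ can be improved from $(\delta,a)$ to $(\delta y_0,a/8)$. The corrections are $\cO(\delta q^{3/2})$ in $U$ and $\cO(\delta)$ in $\rho$ and $c$.

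\emph{Step 2: inner correction.} On $|y|\le a$ solve $K_{yyyy}=-F/q$ with zero Cauchy data. Then $K=\cO(\delta q^{3/2})$, and $K$ has inner form. Add $\chi_{a/2}K$ to $U$. For $|y|\le a/2$ the new residual is
\[
(\D+\rho)K+(v-q)K_{yyyy}+K_y(V+K_{yyyy})=\cO(\delta y_0\sqrt q).
\]
Elsewhere it remains $\cO(\delta\sqrt q\,\y^2)$.

\emph{Step 3: outer correction.} Let $f=-\Pi_\Xi(1-\chi_{a/4})F$, with $\Xi$ so large that the discarded modes are $\cO(\delta y_0|y|\y^2)$. Apply Lemma \ref{ode}(1) to each mode, with $p=3$ for the odd part and $p=2$ for the even part. This gives tame $\rho',c'=\cO(\delta)$ and a tame $W$ such that
\[
\cH W+\rho'y^3/3-c'y^2=f .
\]
Here $W=\cO(\delta|y|^3)$ for $|y|\ge a/8$, and $W=\cO(\delta y^4)$ for $a/8\le|y|\le a/4$. Add $(1-\chi_{a/8})W$, $\rho'$ and $c'$ to $U$, $\rho$ and $c$.

For $|y|\le a/4$ the residual changes by $\cO(\delta q)=\cO(\delta y_0\sqrt q)$. For $|y|\ge a/4$ it consists of $\chi_{a/4}F$, the discarded modes, and products of the corrections with each other or with $U-y^3/3$, $\rho$, $c$. Since $U-y^3/3=\cO(b|y|^3)$ there, all these terms are $\cO(\delta y_0\sqrt q\,\y^2)$.

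After $40N$ repetitions we have (1). All corrections made after Step 1 are $\cO(by_0q^{3/2})$, which gives (2).

\emph{Step 4: proof of (3).} The function $U-\sigma^2y-y^3/3$ has zero Cauchy data at $y=0$, and its third derivative is $\cO(b)$. So $(\D+\rho)U\preceq\sigma^2|y|+b|y|^3$ for $|y|\le1$. The first estimate follows by solving \eqref{F} for $V$, and the second by integrating the first three times.

\emph{Step 5: proof of (4).} Let $E$ be the odd part of $U-y^3/3$, and write $\cH E+\rho y^3/3=G$. For $y\ge1$ we have $G=\cO(b^2y^3)$. For $0<y\le1$, multiply \eqref{F} by $y^2/v$ and take the odd part. Since $v/q-1\preceq b$, this gives
\[
G\preceq(\sigma^2y+by^3)\Big(\frac{\sigma^2}q+b\Big)+\frac{b^2\sigma y^2}q+b^2y,\qquad\text{so}\qquad\int_0^1\frac{|G|}y\,dy\preceq b^2 .
\]
Let $\bar\delta$ be the mean of $\sigma^2$. Then $\bar\delta\gtrsim b^{3/2}/\ell$. Average $E$ in $\tau$ and subtract $\bar\delta\,(y-\frac16y^3\ln y)$. Since $\cH_0(y-\frac16y^3\ln y)=y^3/12$, Lemma \ref{ode}(3) yields $\bar\rho+\bar\delta/4\preceq b^2$. Hence $\bar\rho<0$.
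\end{proof}

\subsection{Transfer to the torus}
By Proposition \ref{prof}(4), $A\to\infty$ as $s\to0$. This is what makes the term $D(u)u_x$ negligible.

\begin{lemma}\label{app}
There are a datum $u^0$ as in Theorem \ref{main}, with $\beta=2+2\bar\rho$, and functions $\bar u,\mathsf R$ on $\T$ such that
\[
\bar u_t+\F(\bar u)_x=\mathsf R_x,\qquad\bar u(t)\to u^0\ \text{ in }H^2\text{ as }t\to0 .
\]
For small $t>0$, $\bar u$ is smooth with values in $(0,1)$. The coefficients
\[
\M=\frac{\chi_R(y)\bar u+(1-\chi_R(y))m(\bar u)}A,\qquad\V=\frac{\bar u_{xxx}}A-\frac c{\sqrt s}
\]
have the following properties for small $s$, with $\partial_s$ taken at fixed $x-X$.
\begin{enumerate}
\item $\M=sv$ and $\V=V/\sqrt s$ for $|y|\le R$.
\item For $|y|\ge1$: $\ s|y|^{3/2}\lesssim\M\lesssim sy^2$ and $\sqrt s\,|\V|+s|\M_s|/\M\preceq b$.
\item $\|\mathsf R/(A\sqrt\M)\|_{L^2}\le b^NAs^{1/4}$.
\end{enumerate}
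\end{lemma}

\begin{proof}
For $x\ne0$ let $t_x$ be the time at which $|x|=R\sqrt s$. With $\bU$ from \eqref{bU}, define
\[
\bU^0(x)=(\bU+t\,\bU_x\bU_{xxxx})(x,t_x),\qquad u^0=\bU^0_x\quad\text{for small }|x| .
\]
Extend $u^0$ smoothly to $\T$ with values in $(0,1)$, and $\bU^0$ as its primitive on $(-\frac12,\frac12)$.

Consider the region where $|y|$ is comparable to $R$, in units in which $|x|$ and $A$ are of order one. Then $t$ is of order $R^{-2}$, and $\bU$ has $x$-derivatives $\preceq1$. By Proposition \ref{prof}(1), $\bU_t+\bU_x\bU_{xxxx}\preceq R^{-2}$, also after applying $\partial_x$ and $t\partial_t$. Therefore $\partial_t(\bU+t\bU_x\bU_{xxxx})\preceq R^{-2}$, and
\begin{equation}\label{match}
\bU-(\bU^0-t\,u^0u^0_{xxx})\preceq R^{-4},
\end{equation}
again with derivatives. In the original units this gives, for small $|x|$,
\[
\tfrac12A(t_x)x^2\le u^0\le\tfrac32A(t_x)x^2,\qquad(x\partial_x)^ju^0\preceq u^0 .
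\]
So $u^0$ is comparable to $|x|^\beta$, and $u^0\in W^{2,p}$ for small $b$. As $\rho\preceq b$ and $\bar\rho<0$, we have $|y|^{-1/2}\le A(t_x)/A(t)\le2$ for $|y|\ge R$.

Now set
\[
\bar\bU=\chi_R\bU+(1-\chi_R)\big(\bU^0-t\F(u^0)\big),\qquad\bar u=\bar\bU_x,\qquad\mathsf R=\bar\bU_t+\F(\bar u).
\]
For $|y|\ge2R$ we have $\mathsf R=\F(\bar u)-\F(u^0)$, so $\bar u$ and $\mathsf R$ are periodic. Statements (1) and (2), and the convergence in $H^2$, follow from the bounds above and Proposition \ref{prof}(1).

For (3), we measure each contribution in units of $As^{1/4}$.
\begin{itemize}
\item For $|y|\le3R$, replacing $\F(u)$ by $uu_{xxx}$ costs at most $C_b(As+1/A)$, which tends to zero.
\item The residual $F$ contributes $\preceq b^{4N}R^{5/2}=R^{-3/2}$.
\item By \eqref{match}, the cut-off contributes $\preceq R^{-3/2}$.
\item For $|y|\ge2R$ and small $|x|$ we have $\mathsf R\preceq t(u^0)^3|x|^{-7}\lesssim A^2s/|x|$. By (2), this contributes $\preceq R^{-5/4}$.
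\item On the rest of $\T$ we have $|\mathsf R|\le C_bt$, whose contribution tends to zero.\qedhere
\end{itemize}
\end{proof}

\section{The linearized problem}\label{s4}

From now on $s$ is the time variable and $x$ stands for $x-X$. We work on $s\le s_0=e^{-k_0P}$, with $k_0$ large, and study
\[
\cL W=W_s+\M W_{xxxx}+\V W_x .
\]
The perturbation of $\bar u$ will be $W_x$. So unknowns and equations are understood modulo functions of $s$. We normalize $\int W/\M=0$, and test with $\phi/\M$ where $\int\phi/\M=0$. Put
\[
|W|_s^2=\int\frac{W^2}\M,\qquad\|W\|_s^2=\int W_{xx}^2+\frac{|W|_s^2}s,\qquad q_s=sq=x^2+\sigma^2s .
\]

\subsection{A priori estimates}
For normalized $\phi$ we claim that
\begin{equation}\label{pt}
\phi_x\lesssim s^{1/4}\y^{1/2}\|\phi\|_s,\qquad\phi\preceq s^{1/4}\y^{1/2}\sqrt{q_s}\,\|\phi\|_s,\qquad\int_{|y|\ge1}\frac{\phi_x^2}\M\lesssim\|\phi\|_s^2 .
\end{equation}
By scaling we may take $s=1$. The first bound follows from interpolation on $|y|\le1$ and $|\phi_x-\phi_x(0)|\le|x|^{1/2}\|\phi\|_s$. For the second, note that
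\[
\phi(0)\int\frac1\M=-\int\frac{\phi-\phi(0)}\M\preceq\|\phi\|_s,
\]
while $\int1/\M$ is comparable to $1/\sigma$. The third follows by interpolation on intervals of length $|y|^{1/2}$ and Lemma \ref{app}(2).

Split the transport term as
\[
\V W_x=\frac{\sqrt s\,\sigma r}\M W_x(0)+\mathsf EW .
\]
For normalized $W,\phi$ we have
\begin{equation}\label{bil}
\Big|\int\frac{\mathsf EW\,\phi}\M\Big|+\Big|\int\frac{\M_sW\phi}{\M^2}\Big|\preceq b^{5/8}\|W\|_s\|\phi\|_s,\qquad\sigma^2\sqrt s\int\frac\phi{\M^2}\preceq s^{-1/4}\|\phi\|_s .
\end{equation}
Indeed, let $s=1$. The region $|y|\ge1$ contributes $\preceq b$ to the first estimate, by \eqref{pt} and Lemma \ref{app}(2). On $|y|\le1$ we use Proposition \ref{prof}(3) and $\M_s\preceq\sigma^2+bq$. The contribution of this region is then
\[
\preceq\int_{-1}^1\Big(\frac{\sigma|r||y|^{1/2}}{q^{3/2}}+\frac{\sigma^2}q+b\Big)dy\lesssim\frac{|r|}{\sqrt\sigma}+\sigma+b,
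\]
and \eqref{r} applies. The second estimate follows from $\int q^{-3/2}dy=2\sigma^{-2}$.

Let $\cL_0$ be $\cL$ without the valve:
\[
\cL_0W=\cL W-1_I\,\frac{\sigma^2\theta\sqrt s}\M\,W_x(0).
\]
By \eqref{r}, $\cL_0$ retains a term of the same form, with $\theta$ replaced by a function $\preceq b^{1/4}$. Suppose that $\cL_0W=f$. Let $\|f\|_*$ be the supremum of $\int f\phi/\M$ over normalized $\phi$ with $\|\phi\|_s\le1$. Testing with $W$ and using \eqref{bil}, we find
\[
\frac d{ds}|W|_s^2+\frac1{20}\|W\|_s^2\le\frac1{5s}|W|_s^2+C\|f\|_*^2 .
\]
If $W$ vanishes for small $s$, it follows that
\begin{equation}\label{en}
|W|_S^2+\int_0^S\|W\|_s^2\,ds\lesssim\int_0^S(S/s)^{1/5}\|f\|_*^2\,ds .
\end{equation}

The natural size of $W$ is $\omega=As^{3/2}$. Let $\|g\|_{ul}$ be the supremum of the $L^2(d\tau)$ norms of $g$ over unit intervals. Define
\[
\|f\|_\Y=\Big\|\frac{s^{5/4}}\omega\|f/\sqrt\M\|_{L^2}\Big\|_{ul},\qquad
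\|W\|_\X=\sup_{s\le s_0}\frac{s^{3/4}}\omega\|W\|_s+\|\M W_{xxxx}\|_\Y .
\]

\begin{lemma}\label{L0}
The operator $\cL_0$ has a causal right inverse $\Y\to\X$ of norm at most $b^{-C_0}$, where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
For $s$ away from $0$ the problem is uniformly parabolic. Decompose $f$ over unit intervals in $\tau$ and solve forward for each piece. We have $\|f\|_*\le\sqrt s\,\|f/\sqrt\M\|_{L^2}$, and $\omega^2s^{-1/2}$ grows faster than $s^2$. So the bounds \eqref{en} can be summed, and they control $s^{1/4}|W|_s/\omega$ in $L^\infty$ and $s^{3/4}\|W\|_s/\omega$ in the $ul$ norm.

Now multiply the equation by $W_{xxxx}$. By \eqref{pt} and $\sigma\ge b^{41}$, the lower order terms, divided by $\sqrt\M$, have $L^2$ norm at most $b^{-70}s^{-1/2}\|W\|_s$. Integration over unit intervals in $\tau$ gives the claim.
\end{proof}

\subsection{The response of the neck}
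The next lemma computes the change of the height of the neck caused by a flux $h$ in the same or in an earlier window. We rescale $x$ and $s$ so that the flux acts during $1\le s\le e$.

\begin{lemma}\label{resp}
Let $h$ be supported in $[1,e]$, at times which belong to the window $I_{k+j}$, $j\ge0$, and let $\|h\|_{L^2}=1$. Let $W$ be the causal solution of $\cL_0W=2\sigma^2s\,h/\M$. For times $S\ge1$ in the window $I_k$,
\[
c_*W_x(0,S)=\int_1^S\mathcal K(S,s')h(s')\,ds'+e(S).
\]
The norm of $e$ in $L^2(d\tau)$, on a unit interval around $\ln S$, is $\preceq b^{13/10}S^{1/2}$. The kernel satisfies
\[
\mathcal K\preceq by_0(S-s')^{-1/2}\quad\text{if }j=0,\qquad
\sqrt S\,\mathcal K-\frac\pi2j\,\mathsf r\preceq jb\Lambda^{-1/10}\quad\text{if }j\ge1 .
\]
\end{lemma}

\begin{proof}
By \eqref{bil}, \eqref{en} and \eqref{pt}, the local $L^2(d\tau)$ norm of $W_x(0,\cdot)$ is $\preceq S^{-3/20}$. For $S\ge b^{-2}$ this proves the lemma, with $\mathcal K=\frac\pi2j\mathsf rS^{-1/2}$. So let $S\le b^{-2}$.

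The explicit functions used below decay rapidly for $|x|\ge\sqrt S$. We cut them off at $|x|=b^{-3}$, which causes errors smaller than any power of $b$. On their support $\M=sv$, and hence
\begin{equation}\label{dev}
\frac\M{q_s}-1\preceq b,\qquad\frac{x^2}\M-1\preceq\frac{\sigma^2s}{q_s}+b .
\end{equation}
Put $\eta=b^8$, $\lambda=s-s'+\eta$ and $\lambda_*=S-s+\eta$, where $s'\in[1,e]$ lies in the window and $s'\le s\le S$. If $\lambda$ or $\lambda_*$ is less than $s/2$, then $s$ is close to a window, and $\sigma\le b^{36}$. So in all cases
\begin{equation}\label{small}
\sigma\sqrt{s/\lambda}+\sigma\sqrt{s/\lambda_*}\lesssim b^{3/4}.
\end{equation}

\emph{Step 1: the displaced mass.} Let $\mathcal E=\int_1^sh(s')\Phi_\lambda\,ds'$, and let $Q$ be the normalization of $W-\mathcal E$. Then $Q_x(0)=W_x(0)$. By \eqref{weak}, for normalized $\phi$,
\[
\int\frac{\cL_0Q\,\phi}\M=G_1(\phi)+G_2(\phi),
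\]
where
\begin{gather*}
G_1(\phi)=h\int\Big(\frac{2\sigma^2s}\M-\Phi_\eta\Big)\frac\phi\M,\qquad G_2(\phi)=-\int_1^sh(s')\,k(\phi)\,ds',\\
k(\phi)=\int\partial_\lambda\Phi_\lambda\Big(\frac\phi\M-\frac{\phi-\phi(0)}{x^2}\Big)+\int\frac{\V\,\partial_x\Phi_\lambda\,\phi}\M .
\end{gather*}

In $G_1$ we have $s\in[1,e]$. By Proposition \ref{prof}(3) and \eqref{r}, replacing $\M$ by $q_s$ costs $\preceq b^2|h|\|\phi\|_s$. Then write $\phi$ as $\phi(0)+\phi_x(0)x$ plus a remainder bounded by $|x|^{3/2}\|\phi\|_s$. The linear term drops out by parity, and the remainder contributes $\preceq\eta^{1/4}|h|\|\phi\|_s$. For the constant term we use
\[
2\sigma^2s\int q_s^{-2}=\frac\pi{\sigma\sqrt s}=\int\frac{\Phi_\eta}{q_s}+O(\eta^{-1/2})
\]
and $\phi(0)\preceq\sigma\|\phi\|_s$. Hence
\begin{equation}\label{G1}
G_1(\phi)\preceq b^2|h|\,\|\phi\|_s .
\end{equation}

Next, $|\partial_\lambda\Phi_\lambda|$ and $|\partial_x\Phi_\lambda|$ are bounded by $x^2\lambda^{-2}$ and $|x|\lambda^{-1}$, times a rapidly decaying function of $x/\sqrt\lambda$. Also $\int|V|\y^{-2}dy\preceq b$. With \eqref{dev} and \eqref{small} we obtain, for any $\phi$ with $|\phi|\le\y^{1/2}\sqrt{q_s}$,
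\begin{equation}\label{k}
k(\phi)\preceq\sigma\sqrt s\,\lambda^{-3/2}+b\lambda^{-1}\preceq b^{3/4}\lambda^{-1}.
\end{equation}
By \eqref{pt} and Young's inequality, the dual norm of $G_1+G_2$ is $\preceq b^{3/4}$ in $L^2(ds)$. So \eqref{en} gives
\begin{equation}\label{Q}
\Big(\int_1^S\|Q\|_s^2\,ds\Big)^{1/2}\preceq b^{3/4}S^{1/10}.
\end{equation}

\emph{Step 2: duality.} Let $\psi=\Psi_{\lambda_*}$, and let $\tilde\psi=\psi-\bar\psi$ be its normalization. Since $\psi$ is odd, \eqref{dev} gives
\[
\bar\psi\preceq b\sigma\sqrt{s/\lambda_*},\qquad\sigma^2\sqrt s\int\frac{\tilde\psi}{\M^2}\preceq\frac b{\sqrt{s\lambda_*}} .
\]
Moreover $\|\tilde\psi\|_s\lesssim\lambda_*^{-3/4}+s^{-1/2}\lambda_*^{-1/4}$. By \eqref{weak},
\[
\int\frac{Q\psi_s}\M-\int Q_{xx}\psi_{xx}=\int(Q-Q(0))\psi_s\Big(\frac1\M-\frac1{x^2}\Big)+Q(0)\int\frac{\psi_s}\M .
\]
Here $|\psi_s|$ is bounded by $|x|\lambda_*^{-3/2}$ times a rapidly decaying function of $x/\sqrt{\lambda_*}$. By \eqref{pt}, \eqref{dev} and \eqref{small}, the right-hand side is $\preceq b^{3/4}S^{1/4}\lambda_*^{-1}\|Q\|_s$.

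Test the equation for $Q$ with $\tilde\psi$. The terms containing $\mathsf E$ and $\M_s$ are bounded by \eqref{bil}, and the term containing $Q_x(0)$ by the parity estimate above. We get
\[
\frac d{ds}\int\frac{Q\psi}\M-G_2(\psi)\preceq b^{5/8}S^{1/4}\Big(\frac1{\lambda_*}+\frac1s\Big)\|Q\|_s+|G_1(\tilde\psi)|+|G_2(\bar\psi)| .
\]
Integrate over $1\le s\le S$ and take the $L^2(d\tau)$ norm in $S$. By \eqref{Q} and Young's inequality, the first term on the right contributes $\preceq b^{11/8}S^{1/2}$. The other two contribute $\preceq b^{7/4}$, by \eqref{G1} and by \eqref{k} applied to the constant $\bar\psi\preceq b\lambda_*^{-1/2}\sqrt{q_s}$.

At $s=S$, expanding $Q$ at $x=0$ gives
\[
\int\frac{Q\Psi_\eta}\M-c_*Q_x(0)\preceq bS^{1/4}\|Q\|_S,
\]
which is again admissible by \eqref{Q}. This proves the representation, with
\[
\mathcal K(S,s')=-\int_{s'}^Sk(\psi)\,ds .
\]

\emph{Step 3: the kernel.} As $\psi$ is odd and $\Phi$ is even,
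\[
k(\psi)=\int\partial_\lambda\Phi_\lambda\,\psi\Big(\frac1\M-\frac1{q_s}\Big)+\int\frac{\V\,\partial_x\Phi_\lambda\,\psi}\M .
\]
Outside the wide phases, Proposition \ref{prof}(2)--(3), \eqref{env} and \eqref{r} give $v/q-1\preceq by_0\y^C$ and $\int|V|\y^{-C}dy\preceq by_0$. Since $|\psi|\lesssim|x|\lambda_*^{-1/2}$, we find $k(\psi)\preceq by_0\lambda^{-1}\lambda_*^{-1/2}$. These times contribute $\preceq by_0(S-s')^{-1/2}$ to $\mathcal K$. This settles the case $j=0$.

In a wide phase, $s'/s$ and $s/S$ are at most $\Lambda^{-3/10}$. We may therefore replace $\lambda$ by $s$ and $\psi$ by $x/\sqrt S$. Using Proposition \ref{prof}(2) for $|y|\ge y_0$ and (3) for $|y|\le y_0$, we obtain
\[
s\sqrt S\,k(\psi)-\kappa(\tau)\preceq b\Lambda^{-1/10},
\]
where
\[
\kappa=\frac12\int\Phi'\frac{Z_y}{y^2}\,dy+\int(Z_{yyyy}-c_Z)\frac{\Phi'}y\,dy-\frac\pi4r_Z .
\]
The last term comes from the neck, where $\Phi'\approx-y/2$ and $\int\sigma y^2q^{-2}dy=\pi/2$.

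By \eqref{env}, the integral of $\kappa$ over a wide phase equals its integral over a period, up to an error $\preceq b^{10}$. By \eqref{mean}, the latter is
\[
\frac12\cdot\frac\pi4\mathsf r\int\Phi'\operatorname{sgn}y\,dy+0-\frac\pi4\mathsf r=-\frac\pi2\mathsf r .
\]
There are $j$ wide phases between $s'$ and $S$, which completes the proof.
\end{proof}

\subsection{Solvability with one free parameter}
Let $\omega_k=\omega(\tau_k)$, and let $\langle g\rangle_k=\int_{I_k}\theta g\,d\tau\big/\int_{I_k}\theta\,d\tau$.

\begin{proposition}\label{lin}
For small $b$ there is a linear map $\mathcal S:\Y\times\R\to\X$ such that $W=\mathcal S(f,\alpha)$ satisfies
\[
\cL W=f,\qquad\big\langle\sqrt s\,W_x(0)\big\rangle_{k_0}=\alpha\,\omega_{k_0}.
\]
Its norm is at most $b^{-C_1}$, where $C_1$ is an absolute constant.
\end{proposition}

\begin{proof}
For functions $g$ on $\bigcup_{k\ge k_0}I_k$ set $\|g\|_\sharp=\sup_k\omega_k^{-1}\|1_{I_k}g\|_{ul}$. Since $\theta'/\theta$ is bounded, $|\langle g\rangle_k|\lesssim\omega_k\|g\|_\sharp$. We look for
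\[
W=\cL_0^{-1}\big(f-1_I\sigma^2\theta g/\M\big).
\]
Then $\cL W=f$ holds if $g=\sqrt s\,W_x(0)$ on the windows. This condition reads $g=\mathcal Tg+g_f$, where $g_f$ and $\mathcal Tg$ are the contributions of $f$ and $g$. By Lemma \ref{L0}, $\|g_f\|_\sharp\le b^{-C_0-1}\|f\|_\Y$.

To compute $\mathcal T$, split each window into intervals of length at most one and apply Lemma \ref{resp} with $h=-\theta g/(2s)$. Observe that
\[
\int h\,ds=-\frac12\int\theta g\,d\tau,\qquad\frac{\omega_{k+j}}{\omega_k}=\big(\Lambda^{-3/2}e^{-P\bar\rho}\big)^j,\qquad P\bar\rho\to0\ \text{ as }b\to0 .
\]
By \eqref{Theta}, the leading term with $j=1$ contributes $2\Lambda^{3/2}\langle g\rangle_{k+1}$ to $\mathcal Tg$ on $I_k$. In the norm $\|\cdot\|_\sharp$, the other terms are $\preceq\|g\|_\sharp$ times the following factors:
\begin{itemize}
\item $\Lambda^{-1/10}$, for the error in $\mathcal K$ with $j=1$;
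\item $\sum_{j\ge2}j\Lambda^{3/2-7j/5}$, for the earlier windows;
\item $|\Theta|\,by_0$, for $j=0$;
\item $|\Theta|\,b^{13/10}\sum_{j\ge0}\Lambda^{j+1/5-7j/5}$, for the remainders $e$.
\end{itemize}
Each is bounded by a positive power of $b$. In terms of $\hat g=g/\omega_k$ on $I_k$, we thus have $\mathcal T=2\mathsf S+o(1)$ in operator norm as $b\to0$, where $\mathsf S\hat g=\langle\hat g\rangle_{k+1}$ on $I_k$.

The map $\hat g\mapsto(\hat g-2\mathsf S\hat g,\langle\hat g\rangle_{k_0})$ has a uniformly bounded inverse. Indeed, given $(\hat g_f,\alpha)$, the means $\alpha_k=\langle\hat g\rangle_k$ are determined by
\[
\alpha_{k_0}=\alpha,\qquad\alpha_{k+1}=\tfrac12\big(\alpha_k-\langle\hat g_f\rangle_k\big).
\]
They stay bounded, and $\hat g=\hat g_f+2\alpha_{k+1}$ on $I_k$. The same holds with $\mathcal T$ in place of $2\mathsf S$, by a Neumann series. Finally, $\|1_I\sigma^2\theta g/\M\|_\Y\le b^{-30}\|g\|_\sharp$, so Lemma \ref{L0} bounds $W$.
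\end{proof}

\section{From instability to non-uniqueness}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $N=4C_1+400$, and then $b$ small. Write $u=\bar u+w$ with $w=W_x$. Then $u$ solves \eqref{eq} if
\[
\cL W=-\mathsf R/A-\mathcal N(W),
\]
where
\begin{align*}
A\,\mathcal N(W)={}&\big(m(\bar u+w)-m(\bar u)\big)w_{xxx}+\chi_R\big(m(\bar u)-\bar u\big)w_{xxx}\\
&+\big(m(\bar u+w)-m(\bar u)-w\big)\bar u_{xxx}-\big(D(\bar u+w)(\bar u_x+w_x)-D(\bar u)\bar u_x\big).
\end{align*}
Let $\mathcal B$ be the closed ball of radius $b^{N/2}$ in $\X$. By \eqref{pt} and Lemma \ref{app},
\[
|w|\lesssim As\y^{1/2}\|W\|_\X,\qquad\M\gtrsim b^{82}s\y^{3/2},\qquad\text{so}\qquad|w|\le b^{-83}A\M\,\|W\|_\X .
\]
For $W\in\mathcal B$ and small $s_0$ we therefore have $|w|\le\frac12\min(\bar u,1-\bar u)$, and $m(u)$ is comparable to $m(\bar u)$.

We estimate the Lipschitz constant of $\mathcal N:\mathcal B\to\Y$. The first term contributes $\lesssim b^{N/2-83}$. The second contributes at most $C_bAs$, evaluated at $s_0$. The last two terms are bounded by $C|w|(\bar u|\bar u_{xxx}|+|\bar u_x|)+C|w_x|$, and their differences satisfy the corresponding bound. By construction,
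\[
(\bar u|\bar u_{xxx}|+|\bar u_x|)^2\le C_bA^3m(\bar u).
\]
Also $\|w\|_{L^2}\lesssim\|W\|_s$ and $\M\ge s/C_b$. So these terms contribute at most $C_b\sup_{s\le s_0}(A\sqrt s+1/A)$. This tends to zero with $s_0$, because $\bar\rho<0$. Hence the Lipschitz constant is at most $b^{N/2-84}$ for small $s_0$.

By Lemma \ref{app}(3), $\|\mathsf R/A\|_\Y\le b^N$. For every $|\alpha|\le b^N$, Proposition \ref{lin} now shows that
\[
W\mapsto\mathcal S\big(-\mathsf R/A-\mathcal N(W),\alpha\big)
\]
is a contraction of $\mathcal B$. Let $W^\alpha$ be its fixed point and $u^\alpha=\bar u+W_x^\alpha$. These solutions are distinct, since $\alpha$ is recovered from $W_x^\alpha(0,\cdot)$ on $I_{k_0}$.

It remains to check Definition \ref{def}. For $t>0$ the function $u^\alpha$ takes values in $(0,1)$. Locally in time it belongs to $L^2H^3\cap H^1H^{-1}$, so it is H\"older continuous. Its local primitives solve a uniformly parabolic equation in non-divergence form with H\"older coefficients. Schauder estimates and a bootstrap show that $u^\alpha$ is smooth for $t>0$.

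Next, $\|w\|_{H^1}\lesssim As^{3/4}\to0$, so $u^\alpha(t)\to u^0$ in $H^1$. On a unit interval in $\tau$, the mean values satisfy
\[
\int w_{xx}^2\le\|w_x\|_{L^2}\|w_{xxx}\|_{L^2}\le C_bA^2\sqrt s,\qquad\int m(\bar u)w_{xxx}^2+\int\frac{w_x^2}{m(\bar u)}\le C_bA^3\sqrt s .
\]
The right-hand sides tend to zero. The corresponding integrals for $\bar u$ are bounded, since $\beta$ is close to $2$. This gives $u^\alpha\in L^2(0,T;H^2)$ and condition (2). It also gives the times $t_k$ of Remark \ref{rem}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $u_1=u(x_1,t)$, $u_0=1-u_1$ and $u_2=\dots=u_n=0$. All fluxes which involve an absent species vanish. The remaining equation is \eqref{CH}, with
\[
\bar a=a_{00}-2a_{01}+a_{11},\qquad\bar c=c_{00}-2c_{01}+c_{11}>0 .
\]
Theorem \ref{main} applies.
\end{proof}

\end{document}
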